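# Finite time spiral formation for vortex patches in the inviscid Boussinesq system

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hassainia and Hmidi proved that a regular vortex patch in a planar stratified fluid stays regular for a short time. We show that, unlike Chemin's theorem for the Euler equations, their result cannot be made global. For every smooth patch there is an initial density of class $C^{1+\varepsilon}$, smooth except at one point, for which the boundary rolls up into a logarithmic spiral in finite time. No force, wall or symmetry is used. The proof rests on an approximate controllability property of Rayleigh–Taylor waves.

**Contents.** 1. Introduction. 2. Tools and function spaces. 3. Rayleigh–Taylor waves. 4. Spiral patches. 5. Appendix.

## 1. Introduction

This paper concerns vortex patches in a planar ideal fluid driven by buoyancy. The velocity $v$, the pressure $p$ and the density $\rho$ solve the inviscid Boussinesq system

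$$
\partial_tv+v\cdot\nabla v+\nabla p=\rho\,\vec e_2,\qquad \partial_t\rho+v\cdot\nabla\rho=0,\qquad \operatorname{div}v=0,\qquad x\in\mathbb R^2. \tag{1.1}
$$

The vorticity $\omega=\partial_1v_2-\partial_2v_1$ obeys $\partial_t\omega+v\cdot\nabla\omega=\partial_1\rho$. We write $\psi$ for the flow of $v$.

For a constant density, (1.1) reduces to the Euler equations. By Yudovich's theorem [Y], a patch $\omega_0=\mathbf 1_{\Omega_0}$ then remains a patch, carried by $\Omega_t=\psi(t,\Omega_0)$. Majda [M] suggested that a smooth boundary might become singular in finite time. Chemin [Ch] proved that a boundary of class $C^{1+\varepsilon}$ keeps this regularity forever; see also [BC].

Hassainia and Hmidi [HH] brought this theory to stratified fluids. Suppose that $\omega_0=\mathbf 1_{\Omega_0}$, that $\partial\Omega_0\in C^{1+\varepsilon}$, and that $\rho_0\in L^2\cap C^{1+\varepsilon}$ with $\nabla\rho_0\in L^{3/2}$. They showed that (1.1) has a unique local Lipschitz solution and that $\partial\Omega_t$ remains of class $C^{1+\varepsilon}$. Patches with singular boundaries are treated in [HH, HHZ]. These works leave open whether a regular boundary can break down.

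Finite time singularities of patches are known for the modified SQG equation in the presence of a wall [KRYZ]. For the Euler equations, a patch that already has a corner can form a cusp instantly [EJo], or a spiral in infinite time [EJ2]. For (1.1), blow-up is known in domains with boundary [EJ1, CH]. In the plane, Elgindi and Pasqualotto [EP] obtained it for $C^{1+\varepsilon}$ data with small $\varepsilon$, and it is known with an external force [CLM, AB]. Unforced singularities from smooth data were recently obtained for the three-dimensional Euler equations, following a construction of OpenAI (see [Z1]), and for the porous media equation [D, Z2]. None of these blow-up constructions involves a jump of the vorticity.

Our main result is the following.

**Theorem 1.** *There are absolute constants $\varepsilon\in(0,1)$ and $c_*>0$ with the following property. Let $\Omega_0$ be a bounded domain with $C^\infty$ boundary, and let $x_*$ be a highest point of $\partial\Omega_0$. For every sufficiently small $T>0$ there is a density*

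$$
\rho_0\in L^2\cap C^{1+\varepsilon}(\mathbb R^2)\cap C^\infty(\mathbb R^2\setminus\{x_*\}),\qquad \nabla\rho_0\in L^{3/2},
$$

*such that the solution of (1.1) with $\omega_0=\mathbf 1_{\Omega_0}$ behaves as follows.*

*(i) It exists on $[0,T)$, where $\partial\Omega_t$ is of class $C^{1+\varepsilon}$ and*

$$
\|\nabla v(t)\|_{L^\infty}\le \frac{C}{T-t},\qquad \frac{c}{(T-t)^2}\le\|\nabla\rho(t)\|_{L^\infty}\le \frac{C}{(T-t)^2}.
$$

*(ii) As $t\to T$, the flow $\psi(t)$ converges uniformly to a homeomorphism $\psi(T)$ of the plane.*

*(iii) The boundary of $\Omega_T=\psi(T,\Omega_0)$ is a logarithmic spiral at $x_T=\psi(T,x_*)$. More precisely, along each of the two arcs of $\partial\Omega_T$ ending at $x_T$, a continuous determination of the argument satisfies*

$$
\arg(x-x_T)=c_*\log\frac1{|x-x_T|}+O(1)\qquad\text{as }x\to x_T .
$$

*Moreover, for every $\nu\in(0,1)$, $\|\rho_0\|_{C^\nu}\to0$ as $T\to0$.*

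**Remark 1.** The data satisfy the hypotheses of [HH, Theorem 1], and the patch may be a disc. To our knowledge, this is the first finite time singularity of a smooth vortex patch for (1.1).

**Remark 2.** The exponent $\varepsilon$ is small and we do not compute it. We do not prove that the phenomenon occurs for a density that is smooth everywhere, nor that it is stable.

Let us describe the proof. We mark a particle on the boundary and call *history* the value of $\log\nabla^\perp\rho$ along its trajectory. We prescribe a family of histories in which the stratification is strongly unstable, the gradient grows like $(T-t)^{-2}$, and its direction makes a quick full turn from time to time. We follow this family by adding weak density waves at smaller and smaller scales. Since the boundary is a level set of $\rho$, the turns wind it into a spiral.

Two difficulties arise. The jump of the vorticity is present at every scale, and it destroys the symmetries on which [EP] relies. We therefore place the waves outside the patch, where they hardly feel the jump until it has become negligible. We then need these off-centre waves to steer the history, and to correct every error without help from symmetry. This is the content of Proposition 2. A contour deformation turns the response of the marked particle into a Volterra operator, and Mergelyan's theorem shows that any response can be approximated.

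Several ingredients come from earlier work. The tangential estimates are those of [Ch, BC, HH]. The use of a small Hölder exponent goes back to Elgindi [E], and the Rayleigh–Taylor amplification to [EP]. Cascades of layers were introduced by Córdoba, Martínez-Zoroa and Zheng [CMZ]. Seeding each layer at time zero on an exact solution is also the scheme of [Z1, Z2]. Plane waves on affine flows are classical [CC], as is the comparison of quadratic errors with the maximal growth rate [G]. Complex approximation was used to control patches from the boundary by Glass and Horsin [GH].

Section 2 collects the local theory. Section 3 studies the linear waves and proves the controllability result. Section 4 contains the nonlinear construction. A technical lemma is proved in the Appendix.

## 2. Tools and function spaces

We identify $\mathbb R^2$ with $\mathbb C$, so that $x^\perp=ix$. We write $K$ for the Biot–Savart kernel, $\|\cdot\|_q$ for the $L^q$ norm, $[\cdot]_\alpha$ for the Hölder seminorm, and $\langle x\rangle=1+|x|$. We fix a smooth nondecreasing function $\chi$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

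The letter $C_0$ denotes absolute constants. Seven parameters will be chosen in the order

$$
\mu,\quad a,\quad L,\quad \eta,\quad \delta,\quad h,\quad J .
$$

The parameters $\mu$ and $L$ are large, the others are small, and only $J$ depends on $\Omega_0$. The constants $C,c$ may depend on $\mu,a,L$. The symbols $\lesssim$ and $O(\cdot)$ also allow a dependence on $\eta,\delta$.

For $0<J\le1$ we decompose

$$
\omega=J\mathbf 1_{\Omega_t}+\zeta,\qquad v=u+w,\qquad u=K*\zeta,\qquad w=JK*\mathbf 1_{\Omega_t}.
$$

With $X=\nabla^\perp\rho=(-\partial_2\rho,\partial_1\rho)$ and $D_t=\partial_t+v\cdot\nabla$, the system becomes

$$
D_t\zeta=X_2,\qquad D_tX=P:=X\cdot\nabla v. \tag{2.1}
$$

If $\rho$ vanishes on $\partial\Omega_t$, then $\operatorname{div}(\mathbf 1_{\Omega_t}X)=0$. Hence, for a fixed bilinear map $Q$,

$$
(\operatorname{div}P,\operatorname{curl}P)=(0,X\cdot\nabla\zeta)+Q(\nabla X,\nabla v). \tag{2.2}
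$$

The operator $(\operatorname{div}F,\operatorname{curl}F)\mapsto\nabla F$ is an isometry on $L^2$ and is bounded on $L^3$. By interpolation we can fix $q\in(2,3]$ such that

$$
\|\nabla F\|_q\le 1.01\,\|(\operatorname{div}F,\operatorname{curl}F)\|_q . \tag{2.3}
$$

We put $\alpha=1-2/q\le1/3$, so that $[F]_\alpha\le C_0\|\nabla F\|_q$.

We use Chemin's logarithmic estimate ([Ch], recalled in [HH, Theorem 3]; see also [BC]) in the following form.

**Lemma 1.** *Let $0<\varepsilon<1$ and let $D$ be a bounded open set. Let $X\in C^\varepsilon$ be divergence free, with $\operatorname{div}(\mathbf 1_DX)=0$ and $|X|\ge b>0$ on $\partial D$. Then*

$$
\|\nabla K*\mathbf 1_D\|_\infty\le C_\varepsilon\big(1+|D|+\log(2+\|X\|_{C^\varepsilon}/b)\big).
$$

This is the cited estimate for two vector fields: $X/b$, and $\vec e_1$ cut off within a distance of order $(b/\|X\|_{C^\varepsilon})^{1/\varepsilon}$ from $\partial D$.

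**Definition 1.** A state $(\Omega,\zeta,\rho)$ is *regular* if $\Omega$ is a bounded domain, $\rho\in L^2$, and

$$
\mathcal N:=\|(\zeta,X)\|_{L^{3/2}\cap W^{1,q}}<\infty,\qquad \rho>0\text{ in }\Omega,\qquad \rho=0\text{ and }X\ne0\text{ on }\partial\Omega .
$$

**Proposition 1.** *A regular state generates a unique Lipschitz solution, which stays regular as long as $\int\|\nabla v\|_\infty\,dt$ is finite. The functions $\zeta,X$ are continuous in time with values in $W^{1,q}$, and*

$$
\dot{\mathcal N}\le C_0(1+\|\nabla v\|_\infty+\|X\|_\infty)\,\mathcal N .
$$

*Proof.* Replace $\mathbf 1_\Omega$ by the Lipschitz function $\mathbf 1_\Omega\,\chi(n\rho-1)$, so that the classical local theory [CKN] applies. This part of the vorticity is transported and is annihilated by $X\cdot\nabla$. Thus (2.1)–(2.3) give the differential inequality.

We have $\|\nabla u\|_\infty+\|X\|_\infty\le C_0\mathcal N$. To bound $\nabla w$, apply Lemma 1 to the sets $\Omega_t\cap\{\rho>b\}$, $0<b\le2/n$. On their boundaries,

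$$
|X|\ge\tfrac12\exp\Big(-\int_0^t\|\nabla v\|_\infty\Big)\inf_{\partial\Omega}|X(0)|
$$

for large $n$. This gives bounds uniform in $n$, on a time interval that depends only on $\mathcal N(0)$, $|\Omega|$ and this infimum. We pass to the limit and restart. Continuity in $W^{1,q}$ follows from the transport equations (2.1). Uniqueness is proved in [HH, Section 3.4]. ∎

Let $\gamma(t)\in\partial\Omega_t$ be a particle, and put $\mathsf X=X(t,\gamma)$ and $\varpi=\zeta(t,\gamma)$. Let $A(t)$ be the trace free matrix with $A\mathsf X=P(t,\gamma)$ and $A_{21}-A_{12}=\varpi$. Then $\dot{\mathsf X}=A\mathsf X$ and $\dot\varpi=\mathsf X_2$.

We write $\mathsf X=e^{Z}$ and call $Z$ the *history* of the particle. We shall always have $\varpi(0)=0$, so that $Z$ determines $\varpi$ and $A$:

$$
Ax=\Big(\dot Z-\frac{i\varpi}2\Big)\frac{\mathsf X}{\overline{\mathsf X}}\,\bar x+\frac{i\varpi}2x. \tag{2.4}
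$$

We also define the cones $\mathcal C(c)=\{x:\ x\cdot\mathsf X^\perp\ge c|x||\mathsf X|\}$. A small absolute constant $c_0$ will be fixed in Lemma 4.

**Lemma 2.** *Assume that, for some $\sigma\ge1$, we have $\|\nabla v\|_\infty\le M\sigma$, $\|X\|_\infty\le M\sigma^2$ and $|\mathsf X|\ge\sigma^2/M$. Put*

$$
\mathcal H=\sigma^{-1}\|\nabla\zeta\|_q+\sigma^{-2}\|\nabla X\|_q .
$$

*Then, at the point $\gamma+x$,*

$$
\frac{|X-\mathsf X|}{\sigma^2}+\frac{|\nabla v-A|}{\sigma}+\frac{|v-v(\gamma)-Ax|}{\sigma|x|}\le C_M\Big(\min(1,\mathcal H|x|^\alpha)+J\,\mathbf 1_{x\notin\mathcal C(c_0)}\Big).
$$

*Proof.* The left side is bounded by $C_M$, so we may assume that $\mathcal H|x|^\alpha$ is small. By (2.2), the $C^\alpha$ seminorms of $\zeta/\sigma$, $X/\sigma^2$ and $P/\sigma^3$ are at most $C_M\mathcal H$.

Where $X\neq0$, the matrix $\nabla v$ is a smooth function of $(X,P,\omega)$. Hence $|\nabla v-A|\le C_M(\sigma\mathcal H|x|^\alpha+J\mathbf 1_\Omega)$. Since $\nabla\rho=-X^\perp$, the density is negative in the part of the cone under consideration, which therefore misses $\Omega$. The last term is estimated by integrating along rays. ∎

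## 3. Rayleigh–Taylor waves

### 3.1. Preliminaries

Put $\chi_0(x)=\chi(2-|x|^2)$. Consider the solution without patch that starts from rest with density $-\kappa x_2\chi_0$. For a small absolute constant $\kappa$, it is smooth on $[0,1]$ and $\mathcal N\le C_0\kappa$.

Its vorticity is odd in each variable. So the origin is fixed, and its history is a real function $\phi^\flat<0$. The leading term of $\omega$ is $2\kappa t\,x_1x_2\chi'(2-|x|^2)$, with a remainder of size $C_0\kappa^2t^2$ in $C^1$. Therefore

$$
\dot\phi^\flat=\partial_1v_1(t,0)=\frac1\pi\int\frac{x_1x_2}{|x|^4}\,\omega\,dx>0\qquad\text{on }(0,1].
$$

Fix a smooth convex function $\Theta>0$ on $[0,\infty)$, with $\Theta'\ge1/4$ and $\Theta(y)=y$ for $y\ge1/2$. For $s\ge0$ and $0\le t\le1$ set

$$
\sigma_s(t)=\frac{e^s}{\Theta(e^s(1-t))},\qquad \Delta_s(t)=\int_t^1\sigma_s .
$$

Then $\sigma_s\geq 1$ is nondecreasing in $s$ and in $t$, and $\frac14\sigma_s^2\le\dot\sigma_s\le\sigma_s^2$. Up to absolute constants, $\sigma_s$ equals both $\min(e^s,(1-t)^{-1})$ and $e^{s-\Delta_s}$.

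Let $\phi_s=2\log(\mu\sigma_s)$ on $[1/2,1]$. Continue it smoothly to $[0,1/2]$, independently of $s$, so that $\phi_s=\phi^\flat$ on $[0,1/4]$ and $\dot\phi_s>0$ on $(0,1]$. The *model histories* are

$$
Z_s=(1-\chi(s))\phi^\flat+\chi(s)\phi_s+i\sum_{j\ge1}\chi(s-jL)\,\vartheta_j,\qquad
\vartheta_j(t)=2\pi\,\chi\Big(\frac{a-e^{jL}(1-t)}{a^2}\Big). \tag{3.1}
$$

Each $\vartheta_j$ is one quick turn. We set

$$
t_s=\max(1/4,\,1-3e^{-s}),\qquad t_s'=\max(1/8,\,1-4e^{-s}).
$$

Note that $\partial_sZ_s$ is supported in $[t_s,1]$.

**Definition 2.** A function $Z\in C^1([0,1])$ is *$s$-admissible* if $|Z-Z_s|+\sigma_s^{-1}|\dot Z-\dot Z_s|\le\eta$.

For the rest of this section $Z$ is $s$-admissible, and we drop the index $s$ from $\sigma$ and $\Delta$. We require $a,\eta\le\mu^{-4}$ and $L\ge4\log(1/a)$. The following facts are read off from (3.1).

**(M1)** We have $c\sigma^2\le|\mathsf X|\le C\sigma^2$, and $\operatorname{Re}\dot Z\ge c\sigma$ on $[1/8,1]$, with constants depending only on $\mu$. If $s\ge1$ and $t\ge1/2$, then $e^{-\eta}\le|\mathsf X|/(\mu\sigma)^2\le e^\eta$. Otherwise $\sigma\le C_0$.

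**(M2)** The set $\mathcal B=\{t:\operatorname{Im}Z_s(t)\notin2\pi\mathbb Z\}$ is a union of intervals, on each of which $\int\sigma\le C_0a$. An interval $I$ meets at most $C_0(1+L^{-1}\int_I\sigma)$ of them.

**(M3)** Integrating $\dot\varpi=\mathsf X_2$ and using (M2), we get $|\varpi|\le C_0\mu^2(a+\eta)\sigma\le C_0\mu^{-2}\sigma$. Put $\Sigma_s=\sigma_s+\sum_{jL<s}\dot\vartheta_j$. Then, with $C$ independent of $L$,

$$
|\dot Z|+|A|\le C_0\Sigma_s+C,\qquad \Sigma_s\le C\sigma,\qquad \int_I\Sigma_s\le C_0\Big(1+\int_I\sigma\Big).
$$

We introduce a frame transported by $A$. Let $G=|\mathsf X(1)|$ and $\mathbf e=\mathsf X/G$. Let $\mathbf f$ solve $\dot{\mathbf f}=A\mathbf f$ with $\mathbf f(1)=\mathbf e(1)^\perp$. Since $\det(\mathbf e,\mathbf f)=1$, formula (2.4) shows that $z=\mathbf f/\mathbf e$ satisfies

$$
Y:=\operatorname{Im}z=|\mathbf e|^{-2},\qquad \dot z=-2iY\Big(\dot Z-\frac{i\varpi}2\Big),\qquad z(1)=i .
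$$

Here $Y$ is comparable to $e^{4\Delta}$, and $Y(t')\le C_0Y(t)\exp(-4\int_t^{t'}\sigma)$ for $t\le t'$. Integrating $\operatorname{Re}\dot z=Y(2\operatorname{Im}\dot Z-\varpi)$ backward from $t=1$ gives

$$
|\operatorname{Re}z|\le C_0Y,\qquad \int_I\sigma\,\frac{|\operatorname{Re}z|}{Y}\le C_0+C_0(L^{-1}+\mu^{-2})\int_I\sigma. \tag{3.2}
$$

### 3.2. Growth estimates

The linearization of (2.1) at the affine state $(Ax,\mathsf X)$ is

$$
(\partial_t+Ax\cdot\nabla)\zeta'=X_2',\qquad(\partial_t+Ax\cdot\nabla)X'=AX'+\mathsf X\cdot\nabla u', \tag{3.3}
$$

where $X'=\nabla^\perp\rho'$ and $u'=K*\zeta'$.

Given a scale $\ell>0$, we use the transported coordinates $x=\ell(y_1\mathbf e+y_2\mathbf f)$. Put $\theta=\xi_2/\xi_1$ and $k_\theta=\mathbf f-\theta\mathbf e$. The plane wave $(X',\zeta')=(r_\theta k_\theta,b_\theta)e^{-i\xi\cdot y}$ solves (3.3) when

$$
\dot r_\theta=\frac{G\,b_\theta}{k_\theta\cdot k_\theta},\qquad \dot b_\theta=(k_\theta)_2\,r_\theta,\qquad k_\theta\cdot k_\theta=\frac{(\theta-z)(\theta-\bar z)}{Y}. \tag{3.4}
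$$

We also allow complex $\theta$; then $k_\theta\in\mathbb C^2$ and the dot product is bilinear. We take $b_\theta(0)=0$, and $r_\theta(0)>0$ independent of $\theta$. Introduce

$$
\mathbf u_\theta=(\mathsf r_\theta,\mathsf b_\theta)=\Big(\frac{(1+|\theta|/Y)\,r_\theta}{\mu\sigma^2|\mathbf e|},\ \frac{b_\theta}\sigma\Big),\qquad m=\mathsf r_0+\mathsf b_0 .
$$

The initial value $r_\theta(0)$ is normalized by $m(1)=1$.

**Lemma 3.** *For $t'\le t$,*

$$
m(t')\le Cm(t)\exp\Big(-0.95\mu\int_{t'}^t\sigma\Big),\qquad m\ge ce^{-C\Delta}.
$$

*If $|\theta-z|$ and $|\theta-\bar z|$ are at least $c'Y$ on $[0,t]$, then $|\mathbf u_\theta(t)|\le C\langle\theta\rangle^Cm(t)$. For such $\theta$ in a bounded set, we also have $|\mathbf u_\theta-\mathbf u_0|\le Cm/Y$. The constants do not depend on $a$ or $L$.*

*Proof.* We have $\dot{\mathbf u}_\theta=\sigma M^\theta\mathbf u_\theta$, where the off-diagonal entries are

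$$
M^\theta_{12}=\frac{|\mathsf X|}{\mu\sigma^2}\,\frac{(Y+|\theta|)Y}{(\theta-z)(\theta-\bar z)},\qquad
M^\theta_{21}=\mu\,\frac{Y\mathsf X_1+(\operatorname{Re}z-\theta)\mathsf X_2}{(Y+|\theta|)\,|\mathsf X|}.
$$

The matrix $M^0$ is bounded in terms of $\mu$, and its off-diagonal entries are at least $c$ outside $\mathcal B$. Consider the Riccati equation for $\mathsf b_0/\mathsf r_0$. This ratio stays in $[0,C]$, and in $[c,C]$ for $t\ge1/8$, because an interval of $\mathcal B$ changes it by at most $Ca$. In particular $m$ is comparable to $\mathsf r_0>0$.

For $s\ge1$ and $t\ge1/2$, the diagonal entries of $M^0$ are bounded by $C_0$. The off-diagonal entries are at least $\mu(1-C_0\eta-|\operatorname{Re}z|/Y)$ outside $\mathcal B$, and at least $-C_0\mu$ on $\mathcal B$. Together with (M2) and (3.2), this gives the upper bound on $m(t')$ when $\mu$ and $L$ are large. The lower bound on $m$ follows from the boundedness of $M^0$.

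Let $(r,b)$ be any solution of (3.4) with $\theta=0$. The Wronskian $\mathcal W=r_0b-b_0r$ is constant, and

$$
\frac d{dt}\,\frac r{r_0}=\frac{G\,\mathcal W}{|\mathbf f|^2r_0^2}.
$$

Integrating and using the exponential growth of $m$, we find that the propagator of $\sigma M^0$ from $t'$ to $t$ has norm at most $Cm(t)/m(t')$.

Finally, under the separation assumption, $|M^\theta-M^0|\le C\min(1,|\theta|/Y)$. Moreover,

$$
\int_0^t\sigma\min(1,|\theta|/Y)\le C\min\big(1+\log\langle\theta\rangle,\ |\theta|/Y(t)\big).
$$

Duhamel's formula and Gronwall's lemma give the last two claims. ∎

**Definition 3.** A *seed* is a pair $(g,B)$, where $g\in C_c^\infty(1/2,2)$ and $B$ is a smooth complex valued function with compact support in $[1,\infty)$. Put $\Phi(\xi)=\int B(y)e^{i\xi y}dy$. The *wave* generated by the seed at scale $\ell$ is the solution of (3.3) given by

$$
(\rho',u')=\operatorname{Re}\iint g(\xi_1)\Phi(\xi_2)\,\frac{i\ell}{\xi_1}\Big(r_\theta,\ \frac{b_\theta k_\theta}{k_\theta\cdot k_\theta}\Big)e^{-i\xi\cdot y}\,d\xi .
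$$

At $t=0$ we have $u'=0$, and $\rho'$ is supported in $\{y_2\ge1\}$.

**Lemma 4.** *There is an absolute $c_0>0$ such that, for $0\le j\le3$,*

$$
\frac{|\nabla^ju'|}{\sigma}+\frac{|\nabla^j\rho'|}{\sigma^2}\le C'\,\ell^{1-j}\langle x/\ell\rangle^{-10}\times
\begin{cases}e^{-0.9\mu\Delta}&\text{for all }x,\\ e^{-2\mu\Delta}&\text{for }x\notin\mathcal C(2c_0).\end{cases}
$$

*The constant $C'$ depends on the seed, but not on $s$, $Z$ or $\ell$.*

*Proof.* By Lemma 3, the functions $r_\theta/\sigma^2$ and $b_\theta k_\theta/(\sigma\,k_\theta\cdot k_\theta)$ are holomorphic in the strip $|\operatorname{Im}\theta|\le cY(t)$. They are bounded there by $C\langle\theta\rangle^Cm(t)$. Cauchy's estimates show that $(u'/\sigma,\rho'/\sigma^2)/(\ell m)$ is bounded in the Schwartz class of the variable $y$.

In the upper half-plane, $|\Phi(\xi)|\le C_N e^{-\operatorname{Im}\xi}\langle\xi\rangle^{-N}$ for every $N$. When $y_2\le1/2$, shifting the contour in $\xi_2$ therefore gains a factor $e^{-cY}$.

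Each derivative in $x$, and each power of $\langle x/\ell\rangle$, costs a factor $Ce^{2\Delta}$. Since $m\le Ce^{-0.95\mu\Delta}$ and $\mu$ is large, the first bound follows.

By (3.2), the set $\{y_2>1/2,\ |y_1|<Y\}$ lies in $\mathcal C(2c_0)$ for some absolute $c_0$. Outside this set we gain any power of $Y^{-1}$, which gives the second bound. ∎

### 3.3. Control of the strain

**Proposition 2.** *For all $M,\delta>0$ there is a finite set of seeds with the following property. Let $s\ge0$ and let $Z$ be $s$-admissible. Let $\mathcal D:[0,1]\to\mathbb R^2$ be Lipschitz, vanish on $[0,t_s]$, and satisfy $|\dot{\mathcal D}|\le Me^{4s}$. Then one of these seeds generates a wave such that*

$$
|\mathsf X\cdot\nabla u'(t,0)-\mathcal D(t)|\le\delta\,\sigma^3e^{-0.9\mu\Delta}\qquad\text{for }0\le t\le1 .
$$

*Proof.* We have

$$
\mathsf X\cdot\nabla u'(t,0)=\operatorname{Re}\int_{\mathbb R}\varphi(\theta)\,\dot r_\theta k_\theta\,d\theta,\qquad \varphi(\theta)=\int g(\xi)\Phi(\xi\theta)\,\xi\,d\xi .
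$$

The function $\varphi$ is holomorphic and rapidly decreasing in the upper half-plane. By (M1), we can choose levels

$$
Y(t_s)<Y_1<Y_2<\min_{[0,t_s']}Y
$$

whose gaps are at least $c$, with $c$ independent of $a$. Let $\mathcal S=\{Y_1\le\operatorname{Im}\theta\le Y_2\}$. Let $\delta'>0$ be small and let $N$ be large. We shall choose the seed so that

$$
|\varphi(\theta)|\le\delta'\langle\theta\rangle^{-N}\qquad\text{on }\mathcal S. \tag{3.5}
$$

For $t\le t_s'$, we move the contour to $\operatorname{Im}\theta=Y_1$. Lemma 3 then bounds the integral by $C\delta'\sigma^3m$. This is the required estimate, since $\mathcal D=0$ there.

On $[t_s',1]$ we take $e^{-s}$ as the unit of time, and divide $b$, $r$, $G$, $\mathcal D$ by $e^s$, $e^{2s}$, $e^{2s}$, $e^{3s}$ respectively. This leaves (3.4) unchanged. The interval has length at most $4$, the vectors $\mathbf e,\mathbf f$ are uniformly Lipschitz, and $\dot Y\le-c$. In particular $z$ describes a Lipschitz graph $\Gamma$ over the imaginary axis.

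Let $n(\theta)$ equal $1$ below $\mathcal S$ and $0$ above $\mathcal S$, and let it be affine in $\operatorname{Im}\theta$ on $\mathcal S$. Lemma 5 in the Appendix provides a bounded function $W$, with $|W|\ge c$ on $[t_s,1]$. It also provides a kernel $\tilde r$, with $\tilde r(\tau,\tau)=1$ and $|\partial_t\tilde r|\le C$, such that

$$
\begin{aligned}
\int_{\mathbb R}\varphi\,r_\theta k_\theta\,d\theta={}&\pi G\int_{t_s'}^t(n\varphi)(z(\tau))\,W(\tau)\,\tilde r(t,\tau)\,k_{z(\tau)}(t)\,d\tau\\
&+\frac1{Y_2-Y_1}\iint_{\mathcal S}\varphi\,r_\theta k_\theta .
\end{aligned} \tag{3.6}
$$

Apply $\partial_t-A$, which annihilates $k_\theta$. By Lemma 5(i),

$$
|\dot r_\theta|\le C\langle\theta\rangle^C\,\frac{\log(2+1/\operatorname{dist}(\theta,\Gamma))}{|\theta-z(t)|}.
$$

This is locally integrable in the plane, uniformly in $t$. By (3.5), the last term of (3.6) thus contributes at most $C\delta'$. The first term gives $\mathcal V[(n\varphi)(z)W]$, where

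$$
\mathcal V[H](t)=\pi G\operatorname{Re}\Big(H(t)k_{z(t)}(t)+\int_{t_s'}^tH(\tau)\,\partial_t\tilde r(t,\tau)\,k_{z(\tau)}(t)\,d\tau\Big).
$$

Now $k_{z(t)}(t)=Y(\mathbf e^\perp-i\mathbf e)$, so $H\mapsto\operatorname{Re}(Hk_{z(t)}(t))$ is a real isomorphism from $\mathbb C$ onto $\mathbb R^2$. Hence $\mathcal V[H]=\mathcal D$ is a Volterra equation of the second kind with a bounded kernel. Its solution $H$ vanishes before $t_s$. It remains to achieve (3.5) together with

$$
|\varphi(z(\tau))-H(\tau)/W(\tau)|\le\delta'\qquad\text{on }[t_s',1], \tag{3.7}
$$

where the quotient is set to zero before $t_s$.

*Compactness.* The triples $(z,H/W,Y_1)$, with the time interval mapped affinely onto $[0,1]$, form a relatively compact subset of $C^0\times C^0\times\mathbb R$. To see this, take any sequence of data. After extraction, $\mathbf e,\mathbf f,G,\mathcal D$ and the levels converge uniformly. By Lemma 3 and Montel's theorem, the holomorphic functions $\theta\mapsto(r_\theta,b_\theta)(t_s')$ converge locally uniformly.

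The functions $W$ and $\tilde r$ are obtained from Volterra equations whose kernels are uniformly bounded and converge off the diagonal (see the proof of Lemma 5). So $W$ converges uniformly on $[t_s,1]$. Likewise $\partial_t\tilde r$ converges boundedly, and locally uniformly off the diagonal. Therefore $H$ converges uniformly to a continuous function.

The strict forms of (3.5) and (3.7) are open conditions on the triple. It thus suffices to find one seed for each triple in the closure.

*Approximation.* Take a nonnegative bump $B_0$ supported in a short interval $[1,1+c]$. Its transform $\Phi_0$ has no zero on $\Gamma$. Since $Y$ is strictly decreasing, the compact set

$$
\{|\mathsf w|\le e^{-Y_1}\}\cup\{e^{i\theta}:\theta\in\Gamma\}
$$

is a disc with a simple arc attached at one point. Its complement is connected.

Consider the function equal to $0$ on the disc and to $H(\tau)/\big(W(\tau)\Phi_0(z(\tau))\big)$ at $e^{iz(\tau)}$. It is continuous on this set and holomorphic in its interior. By Mergelyan's theorem [R, Theorem 20.5], it is a uniform limit of polynomials $\sum c_j\mathsf w^j$.

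Put $B=\sum c_jB_0(\cdot-j)$. Then $\Phi(\theta)=\Phi_0(\theta)\sum c_je^{ij\theta}$, so for a good enough polynomial $\Phi$ satisfies (3.5) and (3.7) with $\delta'/2$. Taking for $g$ a sufficiently concentrated approximation of the Dirac mass at $1$, we get both conditions for $\varphi$. We conclude by choosing $\delta'=\delta/C$. ∎

## 4. Spiral patches

### 4.1. General statement

It is convenient to fix the blow-up time and to make the patch weak.

**Theorem 2.** *Let $\Omega_0$ and $x_*$ be as in Theorem 1. Let $J$ be sufficiently small and put $d=e^{-1/\sqrt J}$. There is a density $\rho_0$, with the regularity stated in Theorem 1 and with*

$$
\|\rho_0\|_\infty\lesssim d,\qquad\|\nabla\rho_0\|_\infty\lesssim1,
$$

*such that the solution with $\omega_0=J\mathbf 1_{\Omega_0}$ satisfies (i)–(iii) with $T=1$.*

*Proof of Theorem 1.* Take $J=T$ and replace $(v,\rho)$ by $(T^{-1}v,T^{-2}\rho)(t/T,x)$. By interpolation, the new initial density has $C^\nu$ norm $O(T^{-2}d^{1-\nu})$, which tends to zero with $T$. ∎

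### 4.2. The approximating solutions

We construct exact solutions $(v^n,\rho^n)$ on $[0,1]$, all with initial vorticity $J\mathbf 1_{\Omega_0}$. The marked particle is $\gamma^n=\psi^n(t,x_*)$.

Choose $F\in C_c^\infty$, positive in $\Omega_0$ and vanishing with nonzero gradient on $\partial\Omega_0$, such that $\nabla F(x_*)=-\vec e_2$. Set

$$
\rho^0(0,x)=\kappa\big(\chi_0((x-x_*)/d)+d^{10}\big)F(x).
$$

For small $J$, this solution exists on $[0,1]$ and

$$
\|X^0\|_\infty+\|\nabla u^0\|_\infty+\|\nabla w^0\|_\infty\le1,\qquad\|\nabla(\zeta^0,X^0)\|_q\le d^{-\alpha},\qquad\|Z^0-\phi^\flat\|_{C^1}\le\delta. \tag{4.1}
$$

Indeed, (1.1) is invariant under $(v,\rho)\mapsto d^{-1}(v,\rho)(t,x_*+dx)$. As $J\to0$, the rescaled density converges to $-\kappa x_2\chi_0$ in the norms of Definition 1. As long as the rescaled $\mathcal N$ is at most $1$, Lemma 1 in the original variables bounds $\|\nabla w^0\|_\infty$ by a multiple of $J\log(1/d)=\sqrt J$. Proposition 1 then keeps $\mathcal N\le C_0\kappa$ on $[0,1]$.

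In the frame moving with the particle, compactness and uniqueness show that the rescaled $(\zeta^0,X^0,\nabla u^0)$ converge locally uniformly to those of the solution of Section 3.1. Since $|A^0-\nabla u^0(\gamma^0)|\le C_0\|\nabla w^0\|_\infty$, we obtain (4.1).

We now set

$$
s_n=nh,\qquad \ell_n=d\,h^{(n+1)/\alpha},\qquad \varepsilon=\frac{\alpha h}{\log(1/h)},\qquad\beta=\frac\alpha3,
$$

and we abbreviate $\sigma_{(n)}=\sigma_{s_n}$ and $\mathfrak e_n=e^{-0.9\mu\Delta_{s_n}}$. Note that $(\ell_0/\ell_n)^\varepsilon=e^{s_n}$ and $\ell_{n+1}\le h^3\ell_n$. For $m\le n$ and $j=1,2$,

$$
\mathfrak e_m\le C2^{n-m}\mathfrak e_n,\qquad\sum_{m\le n}h\,\sigma_{(m)}^j\mathfrak e_m\le C\sigma_{(n)}^j. \tag{4.2}
$$

Suppose that $(v^{n-1},\rho^{n-1})$ has been constructed, and that its history $Z$ is $s$-admissible with $s=s_{n-1}$. Put $E=Z-Z_s$ and

$$
\Lambda=\partial_sZ_s-E(1)\,\chi\big(1-2e^s(1-t)\big),\qquad
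\mathcal D=\mathsf X\big(\dot\Lambda+(2i\dot Z_s+\varpi)\operatorname{Im}\Lambda\big). \tag{4.3}
$$

Here $\Lambda$ is the desired variation of the history, and its second term corrects the accumulated error.

Proposition 2 applies to $\mathcal D$, with $M$ depending only on $\mu$ and $a$. Let $(u_n',\rho_n')$ be $h$ times the resulting wave at scale $\ell_n$, and define

$$
\rho^n(0,x)=\rho^{n-1}(0,x)+\rho_n'(0,x-x_*).
$$

The vector $\mathsf X(0)$ is a positive multiple of $\vec e_1$. The added term is therefore supported strictly above the horizontal line through $x_*$, away from $\overline\Omega_0$. So the new data are regular, and $\mathsf X(0)$ is unchanged.

### 4.3. A priori estimates

In the next statement $\sigma=\sigma_{(n)}$, $\ell=\ell_n$ and $\mathfrak e=\mathfrak e_n$. The quantity $\mathcal H^n$ is that of Lemma 2, and the wave is centred at $\gamma^{n-1}$.

**Proposition 3.** *For every $n$, the solution $(v^n,\rho^n)$ is regular on $[0,1]$. Its history is $s_n$-admissible with $\eta/2$ in place of $\eta$, and*

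$$
\begin{gathered}
\|X^n\|_\infty\le1.01\mu^2\sigma^2+C,\qquad\|\nabla u^n\|_\infty\le C_0\Sigma_{s_n}+C,\\
\|\nabla w^n\|_\infty\le\sigma,\qquad\mathcal H^n\lesssim h\ell^{-\alpha}\mathfrak e .
\end{gathered} \tag{4.4}
$$

*For $n\ge1$,*

$$
\sigma^{-2}\|\rho^n-\rho^{n-1}\|_\infty+\sigma^{-1}\|v^n-v^{n-1}\|_\infty+\|\psi^n-\psi^{n-1}\|_\infty\lesssim h\ell\,\mathfrak e, \tag{4.5}
$$

$$
\sigma^{-2}\|X^n-X^{n-1}-X_n'\|_\infty+\sigma^{-1}\|\nabla(u^n-u^{n-1}-u_n')\|_\infty\lesssim h^{1+\beta}\mathfrak e, \tag{4.6}
$$

$$
\sigma^{-2}|\mathsf X^n-\mathsf X^{n-1}-X_n'(\gamma^{n-1})|+\sigma^{-1}|A^n-A^{n-1}-\nabla u_n'(\gamma^{n-1})|\lesssim h^{1+\beta}\mathfrak e. \tag{4.7}
$$

*Proof.* We argue by induction. The case $n=0$ is (4.1). For $n\ge1$, we work on the largest time interval on which

$$
\mathcal H^n\le\ell^{-\alpha}\mathfrak e,\qquad
\frac{\|X^n-X^{n-1}\|_\infty+|\mathsf X^n-\mathsf X^{n-1}|}{\sigma^2}+\frac{\|\nabla(u^n-u^{n-1})\|_\infty+|A^n-A^{n-1}|}{\sigma}\le(h\mathfrak e)^{1/2}. \tag{4.8}
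$$

These inequalities are strict at $t=0$, and they hold on $[0,1]$ for all earlier indices. Steps 1–3 use the earlier indices only through (4.8), their admissibility and the first three bounds in (4.4). Hence the constants do not deteriorate with $n$.

**Step 1: the velocity of the patch.** Interpolating between the two bounds in (4.8), we get for $m\le n$

$$
\|X^m-X^{m-1}\|_{C^\varepsilon}\lesssim\sigma_{(m)}^2\ell_m^{-\varepsilon}\mathfrak e_m^{1/2}\lesssim\ell_0^{-\varepsilon}\sigma_{(m)}^3\mathfrak e_m^{1/4}. \tag{4.9}
$$

Thus $\|X^n\|_{C^\varepsilon}\le C'd^{-1}\sigma^3$, where $C'$ depends on $h$ and $\Omega_0$ but not on $n$ or $J$. On the boundary of the patch,

$$
|X^n|\ge \frac{d^{10}}{C'}\exp\Big(-\int_0^t\|\nabla v^n\|_\infty\Big).
$$

Lemma 1 and (M3) give

$$
\|\nabla w^n\|_\infty\le C'J\Big(\log\frac1d+\log\sigma+\int_0^t\|\nabla w^n\|_\infty\Big).
$$

By Gronwall's lemma, $\|\nabla w^n\|_\infty\le\sigma$ for small $J$.

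Consequently $\|\nabla v^n\|_\infty\le C_0\Sigma_{s_n}+C$ and $\|X^n\|_\infty\le1.02\mu^2\sigma^2+C$, and Lemma 2 applies. By (M3), for large $\mu$, the rate

$$
\mathcal R=1.04\mu\sigma+C_0\Sigma_{s_n}+C\qquad\text{satisfies}\qquad\int_I\mathcal R\le1.1\mu\int_I\sigma+C. \tag{4.10}
$$

**Step 2: the high norm.** In this step only, centre all the waves at $\gamma^n$, which we take as the origin of $x$. We drop the index $n$ from the solution. The $m$-th wave is transported by $\bar v_m=\dot\gamma+A^{m-1}x$. Put

$$
\tilde\zeta=\zeta-\sum_{m\le n}\zeta_m',\qquad\tilde X=X-\sum_{m\le n}X_m',\qquad\tilde P=P-\sum_{m\le n}\big(A^{m-1}X_m'+\mathsf X^{m-1}\cdot\nabla u_m'\big).
$$

By (2.1), (2.2) and (3.3),

$$
D_t\tilde\zeta=\tilde X_2-\sum(v-\bar v_m)\cdot\nabla\zeta_m',\qquad D_t\tilde X=\tilde P-\sum(v-\bar v_m)\cdot\nabla X_m',
$$

$$
\begin{aligned}
(\operatorname{div}\tilde P,\operatorname{curl}\tilde P)={}&(0,X\cdot\nabla\tilde\zeta)+Q(\nabla\tilde X,\nabla v)\\
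&+\sum\Big(\big(0,(X-\mathsf X^{m-1})\cdot\nabla\zeta_m'\big)+Q(\nabla X_m',\nabla v-A^{m-1})\Big).
\end{aligned}
$$

Let $N=\sigma^{-1}\|\nabla\tilde\zeta\|_q+\mu^{-1}\sigma^{-2}\|\nabla\tilde X\|_q$ and $V_m=(\zeta_m'/\sigma_{(m)},X_m'/\sigma_{(m)}^2)$. The sharp constant in (2.3) gives

$$
\dot N\le\mathcal RN+C\sigma\sum_{m\le n}\big\|\Xi_m\big(|\nabla V_m|+|x||\nabla^2V_m|\big)\big\|_q,
$$

where

$$
\Xi_m=\frac{|X-\mathsf X^{m-1}|}{\sigma^2}+\frac{|\nabla v-A^{m-1}|}\sigma+\frac{|v-\bar v_m|}{\sigma|x|}.
$$

We use Lemma 2, the inequality $\min(1,y)\le y^{1/2}$, and (4.8) for the indices between $m$ and $n$. This yields

$$
\Xi_m\lesssim\big(|x/\ell_n|^{\alpha/2}+2^{n-m}\big)\mathfrak e^{1/2}+\mathbf 1_{x\notin\mathcal C(c_0)} .
$$

For $t\le t_{s_{m-1}}$, the models $Z_{s_{m-1}}$ and $Z_{s_n}$ coincide. The directions of $\mathsf X^{m-1}$ and $\mathsf X^n$ then differ by $C_0\eta$ at most, so the second bound of Lemma 4 holds outside $\mathcal C(c_0)$. For later times the two bounds of that lemma are equivalent.

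Using (4.2) and $\ell_m^{-\alpha}=h^{n-m}\ell^{-\alpha}$, we find that the $m$-th term of the sum is

$$
\lesssim h\,\ell^{-\alpha}\,(4h^{1/2})^{n-m}\,\mathfrak e^{3/2}.
$$

Now $\mathfrak e^{3/2}=e^{-1.35\mu\Delta}$ decays backward in time faster than (4.10) allows errors to grow. Also $N(0)\lesssim d^{-\alpha}=h^{n+1}\ell^{-\alpha}$ and $e^{1.1\mu\Delta(0)}\lesssim2^n$. Duhamel's formula therefore gives $N\lesssim h\ell^{-\alpha}\mathfrak e$. Adding back the waves, we obtain $\mathcal H^n\lesssim h\ell^{-\alpha}\mathfrak e$.

**Step 3: the difference of two solutions.** Centre the last wave $(u',\rho')$ at $\gamma^{n-1}$ again. Let $\bar v=\dot\gamma^{n-1}+A^{n-1}(x-\gamma^{n-1})$, and put

$$
\check v=v^n-v^{n-1}-u',\qquad\check\rho=\rho^n-\rho^{n-1}-\rho'.
$$

These functions belong to $L^2$ and vanish at $t=0$. They solve

$$
\begin{aligned}
(\partial_t+v^n\cdot\nabla)\check v+\check v\cdot\nabla(v^{n-1}+u')+\nabla\check p&=\check\rho\,\vec e_2-F_1,\\
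(\partial_t+v^n\cdot\nabla)\check\rho+\check v\cdot\nabla(\rho^{n-1}+\rho')&=-F_2,
\end{aligned}
$$

where

$$
\begin{aligned}
F_1&=(v^{n-1}-\bar v+u')\cdot\nabla u'+(\nabla v^{n-1}-A^{n-1})u',\\
F_2&=(v^{n-1}-\bar v+u')\cdot\nabla\rho'-(X^{n-1}-\mathsf X^{n-1})^\perp\cdot u'.
\end{aligned}
$$

We have $\mathcal H^{n-1}\ell^\alpha\lesssim h\mathfrak e$, and we may assume $J\le h$. Lemmas 2 and 4 then give

$$
\sigma^{-2}\|F_1\|_2+\sigma^{-3}\|F_2\|_2\lesssim h^2\ell^2\mathfrak e^2 .
$$

The energy $\sigma^{-1}\|\check v\|_2+\mu^{-1}\sigma^{-2}\|\check\rho\|_2$ grows at most at the rate (4.10). Hence

$$
\sigma^{-1}\|\check v\|_2+\sigma^{-2}\|\check\rho\|_2\lesssim h^2\ell^2\mathfrak e^2. \tag{4.11}
$$

The inequality $\|f\|_\infty^2\le C_0\|f\|_2\|\nabla f\|_\infty$, together with Gronwall's lemma for the flows, yields (4.5).

Next, the function $f=\mathbf 1_{\Omega_t^n}-\mathbf 1_{\Omega_t^{n-1}}$ has mean zero and solves

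$$
\partial_tf+v^{n-1}\cdot\nabla f=-\operatorname{div}\big((v^n-v^{n-1})\mathbf 1_{\Omega_t^n}\big).
$$

Therefore

$$
\frac d{dt}\|f\|_{\dot H^{-1}}\le C_0\|\nabla v^{n-1}\|_\infty\|f\|_{\dot H^{-1}}+\|v^n-v^{n-1}\|_2 ,
$$

and so $\|w^n-w^{n-1}\|_2\lesssim Jh\ell^2\mathfrak e$. Consequently $\sigma^{-1}\|u^n-u^{n-1}-u'\|_2\lesssim h^2\ell^2\mathfrak e$.

Put $\ell'=h^{1/3}\ell$. We obtain (4.6) from Step 2 and the inequality

$$
\|\nabla f\|_\infty\le C_0\big(\ell'^{-2}\|f\|_2+\ell'^{\alpha}[\nabla f]_\alpha\big).
$$

To prove (4.7), average $\nabla\check v$ and $\nabla\check\rho$ against a smooth bump of radius $\ell'/10$, centred at $\gamma^{n-1}+\ell'(\mathsf X^{n-1})^\perp/|\mathsf X^{n-1}|$. By (4.11), these averages are $O(h^{4/3}\sigma\mathfrak e)$ and $O(h^{4/3}\sigma^2\mathfrak e)$.

Since $|\gamma^n-\gamma^{n-1}|\lesssim h\ell$, the support of the bump lies in the cones of both solutions. By Lemmas 2 and 4, each term of the averages equals its central value up to the error allowed in (4.7).

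We have now improved both inequalities in (4.8). By continuity and Proposition 1, the solution exists on $[0,1]$, and all the above estimates hold there.

**Step 4: the uniform bounds.** Given $x$, let $k$ be the largest index in $[1,n]$ such that $|x-\gamma^n|\le h\ell_k$, and let $k=0$ if there is none. By (4.5), $|\gamma^n-\gamma^{m-1}|\lesssim h\ell_m$ for $m\le n$.

We apply Lemma 4 to the quantities $V=X_m'/\sigma_{(m)}^2$ and $V=\nabla u_m'/\sigma_{(m)}$.

- For $m\le k$, $V(x)$ differs from its central value by $O(h^2\mathfrak e_m)$.
- For $m=k+1$, $V(x)=O(h)$.
- For $m\ge k+2$, $V(x)=O(h^2\mathfrak e_m)$.

Summing (4.6) and (4.7) with the help of (4.2), we find

$$
\begin{aligned}
X^n(x)&=X^0(x)+\mathsf X^k-\mathsf X^0+O(h^\beta\sigma^2),\\
\nabla u^n(x)&=\nabla u^0(x)+A^k-A^0+O(h^\beta\sigma).
\end{aligned} \tag{4.12}
$$

For small $h$, the first two bounds in (4.4) now follow from (4.1), (M1) and (M3). Their constants do not depend on those in (4.6) and (4.7).

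**Step 5: the new history.** We use the notation of (4.3). Let $\lambda=X_n'(\gamma^{n-1})/(h\mathsf X)$, so that $\lambda(0)=0$. By (2.4) and (3.3),

$$
\dot\lambda+(2i\dot Z+\varpi)\operatorname{Im}\lambda=\frac{\mathsf X\cdot\nabla u_n'(\gamma^{n-1})}{h\mathsf X}.
$$

The difference $\lambda-\Lambda$ solves the same equation with the right side replaced by $-2i\dot E\operatorname{Im}\Lambda$, up to an error bounded by $C\delta\sigma\mathfrak e$. This is Proposition 2.

Let $E^n=Z^n-Z_{s_n}$ and

$$
\mathcal E_n=4\|\chi'\|_\infty|E^n(1)|+e^{-s_n}\|\dot E^n\|_\infty .
$$

Let $\iota=1$ if $s$ belongs to one of the intervals $[jL,jL+1]$, $j\geq 1$, and $\iota=0$ otherwise. The function $\operatorname{Im}\Lambda$ is supported in $[t_s,1]$ and is bounded by $C_0(\mathcal E_{n-1}+\iota)$. Gronwall's lemma and (M3) give

$$
|\lambda-\Lambda|+\sigma^{-1}|\dot\lambda-\dot\Lambda|\le C_*\big(\delta+\mathcal E_{n-1}(\mathcal E_{n-1}+\iota)\big)\mathfrak e. \tag{4.13}
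$$

Here and below $C_*$ depends only on $\mu$ and $a$.

By (4.7) and the identity $\dot Z=A\mathsf X/\mathsf X$,

$$
Z^n-Z=h\lambda+O(h^{1+\beta}\mathfrak e),\qquad\dot Z^n-\dot Z=h\dot\lambda+O(h^{1+\beta}\sigma\mathfrak e).
$$

For small $h$, these remainders and the Taylor remainder of $Z_{s+h}-Z_s$ are absorbed by the term $\delta$ in (4.13).

The correction in $\Lambda$ multiplies $E(1)$ by $1-h$, and it adds at most $2he^s\|\chi'\|_\infty|E(1)|$ to $|\dot E|$. The weight $e^{-s_n}$ gains a factor $e^{-h}$. Hence

$$
\mathcal E_n\le(1-h/2)\,\mathcal E_{n-1}+C_*h\big(\delta+\mathcal E_{n-1}(\mathcal E_{n-1}+\iota)\big).
$$

Choose $L\ge8(C_*+1)$. The damping then dominates the contribution of $\iota$ over each period. Since $\mathcal E_0\le C_0\delta$, we get $\mathcal E_n\le C\delta$ for all $n$, provided $\delta$ is small.

It follows that the $m$-th step changes $E$ by at most $Ch\delta\mathfrak e_m$, and $\dot E$ by at most $Ch\delta\sigma_{(m)}\mathfrak e_m$. By (4.2), $|\dot E^n|\le C\delta\sigma$.

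Finally fix $t$. Let $m\le n$ be the last index with $t\ge t_{s_m}$, or $m=0$ if there is none. Then $|E^m(t)|\le C\delta$, and the later steps add at most $C\delta\sum_{k>m}h\mathfrak e_k\le C\delta$. Choosing $C\delta\le\eta/2$ closes the induction. ∎

### 4.4. Existence and uniqueness

By (4.5), the functions $v^n,\rho^n,\psi^n$ converge uniformly on $[0,1]\times\mathbb R^2$. The limit $(v,\rho)$ solves (1.1) with initial vorticity $J\mathbf 1_{\Omega_0}$.

By (4.9), $X^n$ converges in $C^\varepsilon$, locally uniformly in $t\in[0,1)$. In particular $\rho_0\in C^{1+\varepsilon}$. The integrability of $\rho_0$ and $\nabla\rho_0$, and the bound $\|\rho_0\|_\infty\lesssim d$, follow from Lemma 4. The waves are bounded in the Schwartz class of the variable $y$, and $\ell_ne^{C_0s_n}$ decays geometrically. Thus $\rho_0$ is smooth away from $x_*$.

The upper bounds in (i) follow from (4.4). The lower bound follows from (M1) at the marked particle. For $t<1$, the curve $\partial\Omega_t$ lies in the zero set of the $C^{1+\varepsilon}$ function $\rho(t)$, whose gradient does not vanish on it. Hence $\partial\Omega_t$ is of class $C^{1+\varepsilon}$. The solution is Lipschitz before time $1$, so by [HH, Section 3.4] it is the unique solution with these data.

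By (4.4), (4.5) and (M3), for every $n$,

$$
|\psi(1,x)-\psi(1,x')|\ge ce^{-C_0s_n}|x-x'|-O(\ell_n).
$$

For $x\ne x'$ the right side is positive when $n$ is large. So $\psi(1)$ is injective. It is also continuous and at bounded distance from the identity, hence a homeomorphism. This proves (i) and (ii).

### 4.5. The spiral

We work at $t=1$. Let $\gamma=\psi(1,x_*)$, and let $x\ne\gamma$ be a point of $\partial\Omega_1$ close to $\gamma$. Then $\rho(1,x)=0$.

Put $\varrho=|x-\gamma|$. Define $k$ by $h\ell_{k+1}<\varrho\le h\ell_k$, and take $n=k+3$. By (4.5),

$$
e^{-2s_k}|\rho^n(1,x)|+|\gamma-\gamma^n|\lesssim\ell_{k+4}\le h\varrho .
$$

On the segment from $\gamma^n$ to $x$, the index appearing in (4.12) lies between $k-1$ and $n$. Therefore $X^n=\mathsf X^k+O(h^\beta e^{2s_k}+1)$ on this segment. Integrating $\nabla\rho^n=-(X^n)^\perp$ from $\gamma^n$, where $\rho^n$ vanishes, we get

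$$
|(x-\gamma)\cdot(\mathsf X^k)^\perp|\lesssim(h^\beta+e^{-2s_k})\,\varrho\,|\mathsf X^k| .
$$

Let $s(\varrho)=\varepsilon\log(h\ell_0/\varrho)$, which belongs to $[s_k,s_{k+1})$. Since $Z^k$ is admissible, for small $\varrho$ the quantity

$$
\arg(x-\gamma)-\operatorname{Im}Z_{s(\varrho)}(1)
$$

lies within $1/10$ of $\pi\mathbb Z$. Along each arc of $\partial\Omega_1$ ending at $\gamma$ it varies continuously, so it is bounded. By (3.1), $\operatorname{Im}Z_s(1)=2\pi s/L+O(1)$. This proves (iii) with $c_*=2\pi\varepsilon/L$, and completes the proof of Theorem 2. ∎

## 5. Appendix

We keep the notation and the rescaled time of the proof of Proposition 2. Recall that $\Gamma=z([t_s',1])$.

**Lemma 5.** *The following holds on the time interval $[t_s',1]$.*

*(i) If $0\le\operatorname{Im}\theta\le Y_2$ and $\theta\notin\Gamma$, then*

$$
|r_\theta|+|b_\theta|\le C\langle\theta\rangle^C\log\big(2+1/\operatorname{dist}(\theta,\Gamma)\big).
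$$

*(ii) Let $\theta=z(\tau)$ with $Y(\tau)\le Y_2$. The limit $W(\tau)=\lim_{t\uparrow\tau}b_\theta(t)$ exists and is bounded. If $\tau\ge t_s$, then $|W(\tau)|\ge c$. For $t\ge\tau$, the system (3.4) has a unique bounded solution $(\tilde r,\tilde b)(t,\tau)$ equal to $(1,0)$ at $t=\tau$, and $|\partial_t\tilde r|\le C$.*

*(iii) Formula (3.6) holds.*

*Proof.* **(i)** If $\operatorname{dist}(\theta,\Gamma)\ge1$, Lemma 3 applies. Otherwise $\theta$ is bounded, and Lemma 3 bounds the data at time $t_s'$. Let $z(\tau)$ be a point of $\Gamma$ nearest to $\theta$. Since $\dot Y\le-c$,

$$
|k_\theta\cdot k_\theta|\ge c\big(\operatorname{dist}(\theta,\Gamma)+|t-\tau|\big).
$$

For $t\le\tau$, eliminating $r_\theta$ from (3.4) gives a Volterra equation for $b_\theta$. Its kernel is bounded by $C(t-t')/(\tau-t')\le C$. Thus

$$
|b_\theta|\le C,\qquad|r_\theta|\le C\log\Big(2+\frac1{\operatorname{dist}(\theta,\Gamma)+\tau-t}\Big). \tag{5.1}
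$$

For $t\ge\tau$, we insert $|b_\theta(t)|\le C+C(t-\tau)\sup_{[\tau,t]}|r_\theta|$ into the equation for $r_\theta$. Gronwall's lemma then gives (i).

**(ii)** The bounds (5.1) remain valid for $\theta=z(\tau)$ and $t<\tau$, so $W$ exists and is bounded. For $t\ge\tau$, the function $\tilde r$ solves the Volterra equation

$$
\partial_t\tilde r=\frac{G}{k_\theta\cdot k_\theta}\int_\tau^t(k_\theta)_2\,\tilde r\,dt',\qquad\tilde r(\tau,\tau)=1 .
$$

Since $|k_\theta\cdot k_\theta|\ge c(t-\tau)$, it has a unique bounded solution, with bounded derivative.

We turn to the lower bound. Let $\tau\ge t_s$. In this argument the constants are independent of $a$, because (5.1) used only $\dot Y\le-c$, (3.2) and Lemma 3. For $t<\tau$ we have $Y(t)>\operatorname{Im}\theta$, so

$$
Y\operatorname{Re}(k_\theta\cdot k_\theta)=(\operatorname{Re}\theta-\operatorname{Re}z)^2+Y^2-(\operatorname{Im}\theta)^2>0 .
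$$

It follows that

$$
\frac d{dt}\operatorname{Re}(b_\theta\overline{r_\theta})\ge\operatorname{Re}(k_\theta)_2\,|r_\theta|^2 .
$$

For small $\eta$, the coefficient $\operatorname{Re}(k_\theta)_2$ is at least $c/|\mathbf e|$ outside $\mathcal B$. It is at least $-C/|\mathbf e|$ on $\mathcal B$. We integrate from the initial time, where $b_\theta=0$.

By (M2), Lemma 3 and (5.1), the set $\mathcal B$ contributes at least $-Ca\log^2a$. Its complement contributes at least $c$ before time $t_s'$. Indeed, if $s$ is large, Lemma 3 gives $|\mathsf r_\theta|\ge\mathsf r_0/2\ge c$ on an interval where $Y$ is large but bounded. If $s$ is bounded, the same holds near the initial time.

For small $a$, we conclude that $\operatorname{Re}(b_\theta\overline{r_\theta})\ge c$ on $[t_s',\tau)$. At time $\tau-\epsilon$, (5.1) therefore gives

$$
c\le C\big(|W(\tau)|+\epsilon|\log\epsilon|\big)\,|\log\epsilon| .
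$$

Fixing $\epsilon$ small, we obtain $|W(\tau)|\ge c$.

**(iii)** Suppose first that $\mathbf e$ and $\mathbf f$ are smooth on $[t_s',1]$. At time $t$, the function $r_\theta$ is holomorphic in $0\le\operatorname{Im}\theta\le Y_2$ away from $z([t_s',t])$. We compute its jump across this arc. Put

$$
I_\theta(t)=\int_{t_s'}^t\frac{G}{k_\theta\cdot k_\theta}\,dt'=\frac G{2i}\int_{t_s'}^t\Big(\frac1{\theta-z}-\frac1{\theta-\bar z}\Big)dt'.
$$

Let $\theta$ tend to $z(\tau)$ from either side of $\Gamma$. An integration by parts shows that $I_\theta$ converges in $L^2_t$ to limits $I^\pm$ with a logarithmic singularity at $\tau$. With the orientation given by the residue theorem,

$$
I^+-I^-=\frac{\pi G}{\dot z(\tau)}\,\mathbf 1_{t>\tau}.
$$

The pair $(r_\theta-I_\theta b_\theta,\,b_\theta)$ solves a linear system whose coefficients are polynomials of degree two in $I_\theta$. These coefficients converge in $L^1_t$, so the boundary values $(r^\pm,b^\pm)$ exist. They agree for $t<\tau$.

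For $t>\tau$, their difference solves (3.4) and tends to $(\pi GW(\tau)/\dot z(\tau),0)$ as $t\downarrow\tau$. By (ii),

$$
r^+-r^-=\frac{\pi G\,W(\tau)}{\dot z(\tau)}\,\tilde r(t,\tau).
$$

Now deform the real line into the line $\operatorname{Im}\theta=y$, with $Y_1\le y\le Y_2$, together with a loop around the part of the arc below that line. By (i), the ends of the loop contribute nothing. Using $d\theta=\dot z\,d\tau$ and averaging over $y$, we obtain (3.6).

In general, approximate $(\mathbf e,\mathbf f)$ in $C^1([t_s',1])$ by smooth frames of determinant one, keeping the same data at $t_s'$. By (i) and (ii), both sides of (3.6) converge by dominated convergence. ∎

## References

[AB] L. Alpöge, T. Buckmaster, *Blowup for the Boussinesq equations with smooth forcing*, preprint (2026).

[BC] A. Bertozzi, P. Constantin, *Global regularity for vortex patches*, Comm. Math. Phys. 152 (1993).

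[CC] A. Craik, W. Criminale, *Evolution of wavelike disturbances in shear flows: a class of exact solutions of the Navier–Stokes equations*, Proc. Roy. Soc. London A 406 (1986).

[CH] J. Chen, T. Y. Hou, *Finite time blowup of 2D Boussinesq and 3D Euler equations with $C^{1,\alpha}$ velocity and boundary*, Comm. Math. Phys. 383 (2021).

[Ch] J.-Y. Chemin, *Perfect incompressible fluids*, Oxford University Press, 1998.

[CKN] D. Chae, S.-K. Kim, H.-S. Nam, *Local existence and blow-up criterion of Hölder continuous solutions of the Boussinesq equations*, Nagoya Math. J. 155 (1999).

[CLM] D. Córdoba, A. Laín-Sanclemente, L. Martínez-Zoroa, *Finite-time singularity via multi-layer degenerate pendula for the 2D Boussinesq equation with uniform $C^{1,\sqrt{4/3}-1-\varepsilon}\cap L^2$ force*, arXiv:2505.20988.

[CMZ] D. Córdoba, L. Martínez-Zoroa, F. Zheng, *Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\mathbb R^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$*, arXiv:2308.12197.

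[D] M. Dai, *Finite-time blowup for 2D unforced IPM*, arXiv:2610.06712.

[E] T. M. Elgindi, *Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\mathbb R^3$*, Ann. of Math. 194 (2021).

[EJ1] T. M. Elgindi, I.-J. Jeong, *Finite-time singularity formation for strong solutions to the Boussinesq system*, Ann. PDE 6 (2020).

[EJ2] T. M. Elgindi, I.-J. Jeong, *On singular vortex patches, II: long-time dynamics*, Trans. Amer. Math. Soc. 373 (2020).

[EJo] T. M. Elgindi, M. J. Jo, *Cusp formation in vortex patches*, arXiv:2504.02705.

[EP] T. M. Elgindi, F. Pasqualotto, *From instability to singularity formation in incompressible fluids*, arXiv:2310.19780.

[G] E. Grenier, *On the nonlinear instability of Euler and Prandtl equations*, Comm. Pure Appl. Math. 53 (2000).

[GH] O. Glass, T. Horsin, *Approximate Lagrangian controllability for the 2-D Euler equation. Application to the control of the shape of vortex patches*, J. Math. Pures Appl. 93 (2010).

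[HH] Z. Hassainia, T. Hmidi, *On the inviscid Boussinesq system with rough initial data*, J. Math. Anal. Appl. 430 (2015); arXiv:1402.6499.

[HHZ] T. Hmidi, H. Houamed, M. Zerguine, *Rigidity aspects of singular patches in stratified flows*, Tunisian J. Math. 4 (2022).

[KRYZ] A. Kiselev, L. Ryzhik, Y. Yao, A. Zlatoš, *Finite time singularity for the modified SQG patch equation*, Ann. of Math. 184 (2016).

[M] A. Majda, *Vorticity and the mathematical theory of incompressible fluid flow*, Comm. Pure Appl. Math. 39 (1986).

[R] W. Rudin, *Real and complex analysis*, third edition, McGraw-Hill, 1987.

[Y] V. I. Yudovich, *Non-stationary flow of an ideal incompressible liquid*, USSR Comput. Math. Math. Phys. 3 (1963).

[Z1] F. Zheng, *Finite-time blowup of the Euler equation without forcing*, arXiv:2610.02509.

[Z2] F. Zheng, *Finite-time blowup of the IPM equation from smooth initial data without forcing*, arXiv:2610.06544.
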